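\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{openq}[thm]{Open Question}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\sff}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\sing}{sing}

\title[Large isoperimetric sets without curvature decay]{Uniqueness and stability of large isoperimetric sets under nonnegative Ricci curvature, without curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

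\begin{abstract}
Let $(M^n,g)$ be a complete manifold with nonnegative Ricci curvature and Euclidean volume growth, none of whose blow-downs splits a line. We show that for all large volumes, outside a set of finite logarithmic measure, the isoperimetric set is unique and satisfies a quantitative isoperimetric inequality with exponent $2$ and a uniform constant. Its boundary is strictly volume preserving stable whenever it is smooth. The inequality and the uniqueness persist, modulo translations, on $\R^k\times M$.

This removes the curvature decay from a theorem of Antonelli, Pozzetta and Semola, proves their conjecture for surfaces, and answers their question in dimension three. Examples in every dimension show that the bound on the exceptional set is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns isoperimetric sets of large volume in a complete Riemannian manifold $(M^n,g)$, $n\ge2$, such that
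\begin{equation}\label{eq:EVG}
\Ric\ge0,\qquad \theta:=\lim_{r\to\infty}\frac{|B_r(o)|}{\omega_nr^n}>0 .
\end{equation}
Here $|\cdot|$ is the volume, and $P$ will denote the perimeter. The blow-downs of $M$ are metric cones \cite{CC}, which may be singular and need not be unique. Our only further assumption is that
\begin{equation}\label{eq:H}
M=\R^k\times M',\quad 0\le k\le n-2,\quad\text{and no blow-down of $M'$ splits a line.}
\end{equation}
This is the condition under which isoperimetric sets of every large volume were shown to exist in \cite[Theorem 1.2]{ABFP}; see also \cite[Theorem 1.2]{APPS2}. Given \eqref{eq:EVG} and $M\ne\R^n$, it holds if the sectional curvature is nonnegative \cite{ABFP}. It holds with $k=0$ if $n=2$, and also if
\begin{equation}\label{eq:QCD}
|\mathrm{Riem}|\le C\,d(o,\cdot)^{-2},
\end{equation}
by the proof of \cite[Lemma 3.2]{APS}.

Antonelli, Pozzetta and Semola \cite[Theorem 1.1]{APS} proved that if $M\neq\R^n$ satisfies \eqref{eq:EVG} and \eqref{eq:QCD}, then isoperimetric sets are unique and strictly stable for a set of volumes of density $1$ at infinity. Our main result needs no curvature decay, has a smaller exceptional set, and makes the uniqueness quantitative.

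\begin{thm}\label{thm:main}
Let $(M^n,g)$ satisfy \eqref{eq:EVG} and \eqref{eq:H}. There are $c>0$ and a measurable set $\mathcal G\subset(1,\infty)$ with
\begin{equation}\label{eq:log}
\int_{(1,\infty)\setminus\mathcal G}\frac{dV}{V}<\infty
\end{equation}
such that, for each $V\in\mathcal G$, there is an isoperimetric set $E_V$ of volume $V$, and every set $F$ of volume $V$ satisfies
\begin{equation}\label{eq:quant}
\frac{P(F)-P(E_V)}{P(E_V)}\ \ge\ c\,\min_{a\in\R^k}\left(\frac{|(F+a)\triangle E_V|}{V}\right)^2 .
\end{equation}
In particular $E_V$ is unique up to translations along $\R^k$.
\end{thm}

Condition \eqref{eq:log} implies $\mathcal L^1(\mathcal G\cap(r,2r))/r\to1$. The second variation of a constant mean curvature hypersurface $\Sigma$ is
\[
Q(f)=\int_\Sigma|\nabla f|^2-\big(|\sff|^2+\Ric(\nu,\nu)\big)f^2 .
\]
One calls $\Sigma$ \emph{strictly volume preserving stable} if, for some $\lambda>0$, we have $Q(f)\ge\lambda\int f^2$ whenever $\int f=0$.

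\begin{cor}\label{cor:main}
Suppose $k=0$ in Theorem \ref{thm:main}, and let $V\in\mathcal G$. Then $E_V$ is the only isoperimetric set of volume $V$, and
\begin{equation}\label{eq:L1stab}
Q(f)\ge 2c\,\frac{P(E_V)}{V^2}\Big(\int_{\partial E_V}|f|\Big)^2
\end{equation}
for every smooth $f$ with zero mean and compact support in the regular part of $\partial E_V$. If $\partial E_V$ is smooth, as is always the case for $n\le7$, then it is strictly volume preserving stable.
\end{cor}

Under \eqref{eq:QCD} large isoperimetric sets are smooth \cite[Proposition 3.3]{APS}, so the corollary contains \cite[Theorem 1.1]{APS}. For $n=2$ it proves \cite[Conjecture 1.3]{APS}. For $n=3$ it gives a positive answer to \cite[Open Question 1.4]{APS}.

That some volumes must be excluded was discovered in \cite[Theorem 1.2]{APS}. A variant of that construction shows that \eqref{eq:log} is the optimal bound, even under \eqref{eq:QCD}.

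\begin{thm}\label{thm:example}
Let $n\ge2$, and let $\mathcal B\subset[1,\infty)$ be closed with $\int_{\mathcal B}dV/V<\infty$. There is a complete metric on $\R^n$ with nonnegative sectional curvature, satisfying \eqref{eq:EVG}, \eqref{eq:QCD}, and \eqref{eq:H} with $k=0$, such that for all large $V\in\mathcal B$ the isoperimetric sets of volume $V$ are not unique and not strictly volume preserving stable.
\end{thm}

For $n\ge4$ it is not enough to assume that $M$ itself splits no line. The Kasue--Washio metrics \cite{KW}, discussed in \cite[Section 1.4]{ABFP}, satisfy \eqref{eq:EVG}, do not split, and carry a proper isometric action of $\R$. Hence uniqueness fails there for every volume.

Uniqueness for all large volumes is known on manifolds that are $C^{2,\alpha}$-asymptotic to a suitable smooth cone \cite{CEV}. In $\R^n$, inequality \eqref{eq:quant} is the theorem of Fusco, Maggi and Pratelli \cite{FMP}. On closed manifolds the exponent $2$ may fail, although it holds generically \cite{CES}; see \cite{Niu} for generic uniqueness in all dimensions.

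We take two ideas from \cite{APS}. Volumes are selected with a maximal function of the second derivative of the normalized isoperimetric profile, and perimeters are compared by integrating the Laplacian of a signed distance function. The rest of the argument in \cite{APS} writes one boundary as a graph over another with uniform estimates, which are not available here.

We argue by contradiction. A selection principle in the spirit of \cite{CL,AcFM} gives a competitor $F$ with almost constant mean curvature. We restrict its signed distance function to the isoperimetric boundary $\Sigma=\partial E$, and divide by $m=|E\triangle F|$. The truncations of this function satisfy, in the limit, the energy inequality of an eigenfunction with eigenvalue $n-1$. Two estimates turn this into a contradiction.

\subsection*{A spectral gap for isoperimetric boundaries}
For $k=0$ we show that the first eigenvalue of the rescaled $\Sigma$ stays above $n-1$, although we do not know that $\Sigma$ converges intrinsically. Following Choi and Wang \cite{CW}, we extend an eigenfunction harmonically to both sides and add the two Reilly formulas, so that the second fundamental form cancels. The remaining terms are ambient quantities, which pass to the blow-down.

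\subsection*{The region between two boundaries}
We must also exclude that the volume of $E\triangle F$ concentrates where the boundaries are much farther apart than $m$. We foliate a ring containing $E\triangle F$ by level sets of a $p$-harmonic function, with $p=1+1/n$. A Bochner identity of the kind used in \cite{AgFM,BFM} controls the mean curvature of the leaves. We then apply to a leaf a weak Michael--Simon inequality, which follows directly from the Minkowski inequality of Benatti, Fogagnolo and Mazzieri \cite{BFM}. For other inequalities on hypersurfaces under lower Ricci bounds, not used here, see \cite{Ding} and the recent \cite{Deng}.

\subsection*{Open questions}
We obtain uniform coercivity of $Q$ only in $L^1$, and for singular boundaries \eqref{eq:L1stab} is the only form of strict stability that we prove. Under \eqref{eq:QCD}, uniform coercivity in $L^2$ holds by \cite[Theorem 3.1]{APS}.

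\begin{openq}
In Corollary \ref{cor:main}, does $Q(f)\ge cV^{-2/n}\int f^2$ hold on functions of zero mean, for most large $V$?
\end{openq}

\section{The examples: Proof of Theorem \ref{thm:example}}

As in \cite{APS} we use a warped product, but we prescribe it in terms of the enclosed volume. Since $\mathcal B$ is closed and has finite logarithmic measure, there is a smooth $\chi:[0,\infty)\to[0,1]$ that vanishes near $0$, equals $1$ at all large points of $\mathcal B$, and satisfies $0<\int_0^\infty\chi(v)\,dv/v\le1/2$. Define functions of $v$ by
\[
y(v)=1-\int_0^v\chi(s)\frac{ds}s,\qquad \omega_n\varphi^n=\int_0^vy(s)\,ds,\qquad r=\int_0^v\frac{ds}{n\omega_n\varphi(s)^{n-1}} .
\]
Regard $\varphi$ as a function of $r$, and let $g=dr^2+\varphi^2g_{\mathbb S^{n-1}}$. Then $\varphi=r$ near $0$, the centered ball of radius $r$ has volume $v$, and
\[
\varphi'=y\in[\tfrac12,1],\qquad -\varphi\varphi''=n\chi\,\frac{\omega_n\varphi^n}{v}\in[\tfrac n2\chi,\,n\chi].
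\]
The sectional curvatures therefore lie in $[0,n\varphi^{-2}]$, and $\varphi\ge r/2$. This gives \eqref{eq:EVG} and \eqref{eq:QCD}. The blow-down is the cone over a round sphere of radius $y(\infty)<1$, which contains no line.

Let $V\in\mathcal B$ be large. On the centered sphere enclosing volume $V$, a first spherical harmonic $f$ satisfies
\[
Q(f)=\frac{n-1}{\varphi^2}\big(1-\varphi'^2+\varphi\varphi''\big)\int f^2\le\frac{n-1}{\varphi^2}\Big(\frac34-\frac n2\Big)\int f^2<0 .
\]
So the centered ball is not isoperimetric. Since $\varphi$ is increasing, any other rotationally invariant set of volume $V$ has larger perimeter than this ball. Hence no isoperimetric set of volume $V$ is invariant, and rotating one produces others. Its boundary is smooth by \cite[Proposition 3.3]{APS}, and the normal component of some rotation field is a nonzero Jacobi field with zero mean. \qed

\section{Quantitative uniqueness for many volumes}

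In this section we reduce Theorem \ref{thm:main} to three estimates, which are proved in Section \ref{sec:est}. We assume \eqref{eq:EVG} and \eqref{eq:H}, fix $o\in\{0\}\times M'$, and write $\HH=\HH^{n-1}$. The coordinates of $\R^k$ are $x_1,\dots,x_k$, and $x_0:=1$.

Let $I$ be the isoperimetric profile and $J=I^{n/(n-1)}$. By \cite{Brendle},
\begin{equation}\label{eq:isop}
I(v)\ge n(\theta\omega_n)^{1/n}v^{(n-1)/n},
\end{equation}
and large balls show that this is asymptotically sharp. By \cite[Theorem 1.1]{APPS1}, $J$ is concave. Hence $I$ is concave and increasing, and both $J(v)/v$ and $J'_+(v)$ tend to $J'_\infty:=(n^n\theta\omega_n)^{1/(n-1)}$ as $v\to\infty$.

We call $V$ \emph{$\eps$-good} if $J$ is differentiable at $V$ and
\[
|J'_+(v)-J'(V)|\le\eps\,|\log(v/V)|\qquad\text{for all }v\in(V/2,2V).
\]

\begin{thm}\label{thm:good}
There are $\eps,c,V_0>0$ such that \eqref{eq:quant} holds for every $\eps$-good $V\ge V_0$ and every isoperimetric set $E_V$ of volume $V$.
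\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
The derivative of $-J'_+(e^x)$ on $x>-\log2$ is a finite positive measure $\mu$. If $V=e^x>1$ is not $\eps$-good, then $\mu([x-h,x+h])>\eps h$ for some $h>0$. By the weak type maximal inequality, such $x$ form a set of measure at most $C\mu(\R)/\eps$. This gives \eqref{eq:log} for the set $\mathcal G$ of large $\eps$-good volumes. Existence of $E_V$ is \cite[Theorem 1.2]{ABFP}.

For $f$ as in the corollary, take a volume preserving variation $E^t$ of $E_V$ with normal velocity $f$. Then $P(E^t)=P(E_V)+\frac{t^2}2Q(f)+o(t^2)$ and $|E^t\triangle E_V|=|t|\int|f|+o(t)$. So \eqref{eq:quant} gives \eqref{eq:L1stab}. If $\partial E_V$ is smooth, the minimum of $Q$ under the constraints $\int f=0$, $\int f^2=1$ is attained, and is therefore positive.
\end{proof}

\subsection{The setting and the main estimates}\label{sec:setting}

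For the rest of the paper we consider $\eps_i$-good volumes $V_i\to\infty$ with $\eps_i\to0$, and isoperimetric sets $E_i$ of these volumes. We divide distances by $(n-1)/I'(V_i)$, which tends to infinity. We usually omit the index $i$, take it large, and pass to subsequences freely. Constants $C,c>0$ do not depend on $i$, and $o(\cdot)$ refers to $i\to\infty$.

Put $\Sigma=\partial E$ and $S=P(E)=I(V)$. After rescaling $I'(V)=n-1$, so $\Sigma$ has mean curvature $n-1$. Since $J(v)/v$ and $J'$ are scale invariant, we have $V\to\theta\omega_n$ and $S\to n\theta\omega_n$. Concavity and monotonicity of $I$ give
\begin{equation}\label{eq:first}
P(G)\ge S-C\,(V-|G|)_+
\end{equation}
for all sets $G$ of finite volume. Define
\[
\F(G)=P(G)-S-(n-1)(|G|-V).
\]
Goodness gives $J(V+s)\ge J(V)(1+ns/S-C\eps_is^2)$ for $|s|\le V/2$. Raising this to the power $(n-1)/n$, we obtain
\begin{equation}\label{eq:second}
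\F(G)\ge-\Big(\frac{n-1}{2S}+C\eps_i+C|s|\Big)s^2\qquad\text{if }s=|G|-V,\ |s|\le V/2 .
\end{equation}
As $P\ge0$, we can then fix $K$, independent of $i$, such that for all $G$
\begin{equation}\label{eq:Phi}
\Phi(G):=\F(G)+K(|G|-V)^2\ge(|G|-V)^2 .
\end{equation}

A \emph{regular domain} is a bounded open set $G$ which is a $(\Lambda,r_0)$-minimizer of the perimeter for some $\Lambda,r_0>0$, and whose reduced boundary is smooth and dense in $\partial G$. No uniformity of $\Lambda,r_0$ is required. Isoperimetric sets are regular domains. We use the following classical facts \cite{Maggi,Morgan}. The singular set $\sing G$ is compact, of dimension at most $n-8$. Density estimates for volume and perimeter hold, with constants depending on $G$. A point of $\partial G$ nearest to a point off $\partial G$ is regular. We write $H_G$ for the mean curvature with respect to the outer normal.

On either side of $\partial G$, the minimizing normal geodesics from regular points $y$ cover almost every point exactly once. Write the volume element at distance $s$ as $\Theta(y,s)\,ds\,d\HH(y)$, with $\Theta=0$ beyond the cut distance. Before the cut distance, $\Ric\ge0$ gives
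\begin{equation}\label{eq:riccati}
\partial_s\log\Theta\le\frac{\pm H_G(y)}{1\pm sH_G(y)/(n-1)}\le\pm H_G(y),
\end{equation}
where the upper sign refers to the exterior. If $\pm H_G\le n$ and $\psi\ge0$ is locally Lipschitz, it follows that
\begin{equation}\label{eq:ray}
(\psi\Theta)(y,s)\le\psi(y)+\int_0^s\big(|\nabla\psi|+n\psi\big)\Theta\,ds' .
\end{equation}

The next two lemmas use standard arguments and are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:select}
There is $\sigma_0>0$ such that the following holds whenever $\Phi(O)\le\sigma^2$ and $0<\sigma\le\sigma_0$.
\begin{enumerate}
\item[(a)] There is a regular domain $G$ with $|G\triangle O|\le3\sigma$, $\Phi(G)\le3\sigma^2$, $|H_G-(n-1)|\le C\sigma$, and
\begin{equation}\label{eq:inner}
P(G)\le P(G')+C|G\setminus G'|\qquad\text{for all }G'\subset G .
\end{equation}
\item[(b)] If $O$ is bounded and open and $Z\Subset O$, there is a regular domain $G\supset Z$ with $\Phi(G)\le\sigma^2$ and $H_G\ge n-1-C\sigma$.
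\item[(c)] If $U$ is open and $O\Subset U$, there is a regular domain $G\subset U$ with $\Phi(G)\le\sigma^2$ and $H_G\le n-1+C\sigma$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:center}
Let $G=G_i$ be regular domains satisfying \eqref{eq:inner}, with $|G|=V+o(1)$, $P(G)=S+o(1)$ and $H_G\ge n-1-o(1)$. If $\int_Gx_j=0$ for $1\le j\le k$, then $B_{1-o(1)}(o)\subset G\subset B_{1+o(1)}(o)$.
\end{lemma}

We always translate $E$ so that $\int_Ex_j=0$ for $1\le j\le k$. By \eqref{eq:first}, Lemma \ref{lem:center} applies to $E$. We can now state the three estimates.

\begin{prop}\label{prop:sob}
Every Lipschitz function $\psi\ge0$ on $\Sigma$ satisfies
\[
\HH(\{\psi\ge1\})\le C\Big(\int_\Sigma|\nabla^\Sigma\psi|+\psi\Big)^{\frac n{n-1}}.
\]
\end{prop}

\begin{prop}\label{prop:gap}
There is $\lambda_*>n-1$ such that, along a subsequence, every Lipschitz function $f$ on $\Sigma$ satisfies
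\[
\lambda_*\int_\Sigma f^2\le\int_\Sigma|\nabla^\Sigma f|^2+C\sum_{j=0}^k\Big(\int_\Sigma x_jf\Big)^2 .
\]
\end{prop}

\begin{prop}\label{prop:ring}
Fix $\Lambda>0$, and let $0<m=m_i\to0$. Let $G^-\subset G^+$ be regular domains with $d(G^-,M\setminus G^+)\ge m$ and
\begin{gather*}
\big||G^\pm|-V\big|\le\Lambda m,\qquad P(G^\pm)\le S+\Lambda m,\\
H_{G^-}\le n-1+\Lambda m,\qquad H_{G^+}\ge n-1-\Lambda m .
\end{gather*}
Put $\Omega=G^+\setminus\overline{G^-}$. Then for all $t\ge m$
\[
\big|\{y\in\Omega:d(y,\partial\Omega)>t\}\big|\le Cm\Big[(m/t)^{\frac1{2n-2}}+m^{\frac1{2n}}\Big].
\]
\end{prop}

\subsection{Proof of Theorem \ref{thm:good} given Propositions \ref{prop:sob}, \ref{prop:gap} and \ref{prop:ring}}

Suppose the theorem fails. We then have a sequence as above, and sets $O$ of volume $V$, with
\[
\Phi(O)=P(O)-S\le\sigma^2,\qquad 0<\sigma=o(\alpha),\qquad \alpha:=\min_a|(O+a)\triangle E|\le 2V .
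\]
Let $F$ be given by Lemma \ref{lem:select}(a), translated so that $\int_Fx_j=0$ for $1\le j\le k$. Put $m=|E\triangle F|$. Then $m\ge\alpha-3\sigma$, so $\sigma=o(m)$. By Lemma \ref{lem:center}, $m\to0$ and $E\cup F\subset B_2(o)$. Also $|E\setminus F|$ and $|F\setminus E|$ both equal $m/2+o(m)$.

Let $\rho$ be the signed distance from $\partial F$, negative inside, and let $F_t=\{\rho<t\}$. Define $E_t$ in the same way from $E$. Below, $L$ is an arbitrary fixed number, and statements involving $t$ hold for almost every $|t|<Lm$. Error terms are uniform in $t$ but may depend on $L$.

\medskip
\textbf{Step 1.} Let $h=(n-1)(1-\rho)$. We claim that $P(F_t)=S+O(m)$ and
\begin{equation}\label{eq:parallel}
\F(F_t)=-\tfrac{n-1}2St^2+o(m^2),\qquad \Delta\rho=h+\mu\quad\text{on }\{|\rho|<Lm\},
\end{equation}
where $\mu$ is a measure of total variation $o(m^2)$.

By \eqref{eq:riccati}, $\frac d{dt}|F_t|=P(F_t)\le S+O(m)$. So $|F_t|=V+O(m)$, and \eqref{eq:first} gives $P(F_t)=S+O(m)$. It follows that $|F_t|=V+St+o(m)$.

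Again by \eqref{eq:riccati}, $\partial_s\log\Theta\le\pm h+\kappa$ on $\{|\rho|<Lm\}$, for a constant $0\le\kappa=o(m)$. Integrating $\partial_s(\psi\Theta)$ along the normal geodesics shows that the two distributions
\[
\mu_\pm(\psi)=\int_{\partial F}\psi+\int_{\{\pm\rho>0\}}\big(\pm\nabla\psi\cdot\nabla\rho+(\pm h+\kappa)\psi\big)
\]
are nonnegative on $\{|\rho|<Lm\}$. They are thus measures, and $\Delta\rho=h+\kappa\operatorname{sgn}\rho-\mu_++\mu_-$. Testing with functions of $\rho$, we find for $t>0$
\begin{align*}
\mu_\pm(\{|\rho|<t\})&=P(F)-P(F_{\pm t})+\int_{\{0<\pm\rho<t\}}(\pm h+\kappa)\\
&=\F(F)-\F(F_{\pm t})-\tfrac{n-1}2St^2+o(m^2).
\end{align*}
Now $\F(F)=o(m^2)$, while $\F(F_{\pm t})\ge-\frac{n-1}2St^2-o(m^2)$ by \eqref{eq:second}. The left side is nonnegative and $L$ is arbitrary, so the claim follows. The same argument applies to $E$ in place of $F$.

\medskip
\textbf{Step 2.} We relate volumes to the values of $\rho$ on $\Sigma$. For almost every $t$,
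\begin{equation}\label{eq:D}
\begin{aligned}
D(t)&:=\HH(\Sigma\cap\{\rho>t\})-\HH(E\cap\{\rho=t\})\\
&\phantom{:}=S-P(E\cap F_t)=P(E\cup F_t)-P(F_t).
\end{aligned}
\end{equation}
By \eqref{eq:first} and Step 1, the last two expressions give $D(t)=O(m)$.

View $\xi_i=\rho/m$ as a random variable on $(\Sigma,\HH/S)$. For fixed $s<s'$, the coarea formula yields
\begin{equation}\label{eq:law}
\begin{aligned}
\frac{|E\cap\{sm<\rho<s'm\}|}{Sm}&=\int_s^{s'}\PP(\xi_i>r)\,dr+o(1),\\
\frac{|\{sm<\rho<s'm\}\setminus E|}{Sm}&=\int_s^{s'}\PP(\xi_i<r)\,dr+o(1).
\end{aligned}
\end{equation}
In particular $s\,\PP(|\xi_i|>s)\le1/S+o(1)$ for $s>0$. So the laws of $\xi_i$ are tight, and we may assume that they converge to the law of a real random variable $\xi$.

\medskip
\textbf{Step 3.} We claim that no volume is lost in the limit:
\begin{equation}\label{eq:tail}
\lim_{s'\to\infty}\limsup_{i\to\infty}\frac{|(E\triangle F)\cap\{|\rho|>s'm\}|}{m}=0 .
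\end{equation}
Choose $t\in(m,2m)$ so that Step 1 holds at $\pm t$ for both $E$ and $F$. The sets $E_t\cap F_t$ and $E_t\cup F_t$ have volume $V+O(m)$. By submodularity of the perimeter and \eqref{eq:second},
\[
\F(E_t\cup F_t)\le\F(E_t)+\F(F_t)-\F(E_t\cap F_t)\le Cm^2 .
\]
Thus $\Phi(E_t\cup F_t)\le Cm^2$, and likewise $\Phi(E_{-t}\cap F_{-t})\le Cm^2$. Lemma \ref{lem:select}(b),(c) provides $G^+\supset E_m\cup F_m$ and $G^-\subset E\cap F$. By \eqref{eq:Phi} they satisfy the hypotheses of Proposition \ref{prop:ring}.

Let $1\le s<s'$, and let $y\in E\triangle F$ with $|\rho(y)|>s'm$. If $d(y,\Sigma)>sm$, a ball about $y$ of radius larger than $sm$ lies in $E\triangle F$, and hence in $\Omega$. Otherwise, $|\rho|>(s'-s)m$ at the points of $\Sigma$ nearest to $y$. By Proposition \ref{prop:ring} and \eqref{eq:riccati}, the quotient in \eqref{eq:tail} is at most
\[
Cs^{-\frac1{2n-2}}+Cs\,\PP(|\xi_i|>s'-s)+o(1).
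\]
Letting $i$, then $s'$, then $s$ tend to infinity proves \eqref{eq:tail}.

From \eqref{eq:law} and \eqref{eq:tail} we obtain, for every $s\in\R$,
\begin{equation}\label{eq:vol}
\frac{|E\setminus F_{sm}|}{Sm}\to\E(\xi-s)_+,\qquad \frac{|F_{sm}\setminus E|}{Sm}\to\E(s-\xi)_+ .
\end{equation}
Taking $s=0$ shows that $\E\xi=0$ and $\E|\xi|=(n\theta\omega_n)^{-1}\in(0,\infty)$.

For $s>0$ write $[z]_s=\max\{-s,\min\{z,s\}\}$ and $q(s)=\E(|\xi|-s)_+$. We next show that
\begin{equation}\label{eq:orth}
\limsup_{i\to\infty}\Big|\fint_\Sigma x_j[\xi_i]_s\Big|\le2q(s),\qquad 0\le j\le k .
\end{equation}
For $j=0$ this follows from $\E\xi=0$. For $j\ge1$ and $t>0$, apply the trace inequality \eqref{eq:trace1} below in $E$ to $(2\pm x_j)\eta(\rho)$, where $\eta$ approximates $\mathbf 1_{(t,\infty)}$. This gives
\[
\int_{\Sigma\cap\{\rho>t\}}(2\pm x_j)\le\int_{E\cap\{\rho=t\}}(2\pm x_j)+Cm .
\]
Since $D(t)=O(m)$, the integrals of $x_j$ over these two sets differ by $O(m)$. For $t<0$, the same argument in the exterior of $E$ compares $\Sigma\cap\{\rho<t\}$ with $\{\rho=t\}\setminus E$. Integrating in $t$, we get
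\[
\int_\Sigma x_j[\rho]_{sm}=\int_{\{|\rho|<sm\}}x_j(\mathbf 1_E-\mathbf 1_F)+O(m^2).
\]
As $\int_Ex_j=\int_Fx_j$, \eqref{eq:orth} follows from \eqref{eq:vol}.

\medskip
\textbf{Step 4.} We prove that for almost every $s>0$
\begin{equation}\label{eq:energy}
\limsup_{i\to\infty}\fint_\Sigma\big|\nabla^\Sigma[\xi_i]_s\big|^2\le(n-1)\,e(s),\qquad e(s):=\E[\xi]_s^2+2sq(s)+q(s)^2 .
\end{equation}
Let $\eta:\R\to[0,1]$ be Lipschitz with support in $(-Lm,Lm)$, and let $\phi=-\int_\rho^\infty\eta$. The function $\phi$ has compact support, and $\Delta\phi=\eta'(\rho)+\eta(\rho)(h+\mu)$. Let $\phi_\tau$ and $\eta_\tau$ be the heat flows of $\phi$ and $\eta(\rho)$ at time $\tau$. Since $\Ric\ge0$, we have $|\nabla\phi_\tau|\le\eta_\tau\le1$. Therefore
\[
\int_E\Delta\phi_\tau=\int_\Sigma\partial_\nu\phi_\tau\le\int_\Sigma\Big(\eta_\tau-\frac12|\nabla^\Sigma\phi_\tau|^2\Big).
\]
Let $\tau\to0$. The contribution of $\mu$ is bounded by its total variation, so lower semicontinuity gives
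\[
\frac12\int_\Sigma|\nabla^\Sigma\phi|^2\le\int_\Sigma\eta(\rho)-\int_E\big(\eta'(\rho)+\eta(\rho)h\big)+o(m^2).
\]
Now let $\eta\to\mathbf 1_{[-t,t]}$ with $t=sm$. Using \eqref{eq:D}, we obtain
\begin{align*}
\frac12\int_\Sigma|\nabla^\Sigma[\rho]_t|^2&\le D(-t)-D(t)-\int_{E\cap\{|\rho|<t\}}h+o(m^2)\\
&=\F(F_t)-\F(E\cup F_t)-\F(E\cap F_{-t})+(n-1)\int_{E\cap\{|\rho|<t\}}\rho+o(m^2).
\end{align*}
Divide by $\frac{n-1}2Sm^2$. By \eqref{eq:parallel} the first term tends to $-s^2$. By \eqref{eq:second} and \eqref{eq:vol}, the second and third terms are asymptotically at most $(\E(s-\xi)_+)^2$ and $(\E(\xi+s)_+)^2$. By \eqref{eq:law} the fourth tends to
\[
2\int_{-s}^sr\,\PP(\xi>r)\,dr=\E[\xi]_s^2-s^2 .
\]
Since $\E\xi=0$, we have $\E(s\mp\xi)_+=s+\E(\pm\xi-s)_+$. Adding the four terms gives \eqref{eq:energy}.

\medskip
\textbf{Step 5.} Apply Proposition \ref{prop:sob} to $\psi=s^{-2}[\xi_i]_s^2$. By \eqref{eq:energy}, for almost every $s>0$,
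\[
\PP(|\xi|>s)\le C\big(s^{-2}e(s)\big)^{\frac n{n-1}} .
\]
Since $\xi$ is integrable, $e(s)\le Cs$ for $s\ge1$, and so $\PP(|\xi|>s)\le Cs^{-n/(n-1)}$. A bound $\PP(|\xi|>s)\le Cs^{-\beta}$ with $1<\beta<2$ gives $e(s)\le Cs^{2-\beta}$ for $s\ge1$. It therefore improves to the exponent $\beta n/(n-1)$. After finitely many steps the exponent exceeds $2$. Thus $\E\xi^2<\infty$ and $sq(s)\to0$ as $s\to\infty$.

Finally, Proposition \ref{prop:gap}, \eqref{eq:orth} and \eqref{eq:energy} give
\[
\lambda_*\E[\xi]_s^2\le(n-1)e(s)+Cq(s)^2 .
\]
Letting $s\to\infty$, we get $\lambda_*\E\xi^2\le(n-1)\E\xi^2$. This is impossible, since $\lambda_*>n-1$ and $\E|\xi|>0$. \qed

\section{Proofs of the main estimates}\label{sec:est}

We remain in the setting of Section \ref{sec:setting}. Two tools will be used repeatedly.

The first is a family of cutoffs. For a regular domain $G$ there are smooth functions $\zeta_l:M\to[0,1]$, vanishing near $\sing G$ and equal to $1$ outside its $1/l$-neighborhood, such that
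\begin{equation}\label{eq:cutoff}
\Big(\int_M+\int_{\partial G}\Big)\big(|\nabla\zeta_l|^4+|\nabla^2\zeta_l|^2\big)\to0\qquad\text{as }l\to\infty .
\end{equation}
They are constructed in Appendix \ref{app}. Limits in $l$ are always taken with $i$ fixed.

The second is a pair of trace inequalities.

\begin{lemma}\label{lem:trace}
Let $U$ be $E$ or $M\setminus\overline E$, and put $U^t=U\cap\{d(\cdot,\Sigma)<t\}$. Let $\psi\ge0$ be locally Lipschitz on $\overline U\setminus\sing E$, with $\psi$ and $|\nabla\psi|$ integrable on bounded subsets of $U$. Then
\begin{gather}
\int_\Sigma\psi\le\int_U\big(|\nabla\psi|+C\psi\big)\qquad\text{if $\psi$ has bounded support},\label{eq:trace1}\\
\Big|\int_\Sigma\psi-\frac1t\int_{U^t}\psi\Big|\le C\int_{U^t}\big(|\nabla\psi|+\psi\big)\qquad\text{for }t>0 .\label{eq:trace2}
\end{gather}
\end{lemma}

\begin{proof}
Apply \eqref{eq:first} to $E\triangle(U\cap\{\psi>s\})$. This gives
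\[
\HH(\Sigma\cap\{\psi>s\})\le\HH(U\cap\{\psi=s\})+C|U\cap\{\psi>s\}| ,
\]
and integration in $s$ yields \eqref{eq:trace1}. One half of \eqref{eq:trace2} is \eqref{eq:trace1} applied to $\psi\,(1-d(\cdot,\Sigma)/t)_+$. The other half is \eqref{eq:ray}, integrated over $y\in\Sigma$ and averaged over $s\in(0,t)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sob}}

For a bounded set $Z$, let $\capa Z$ be the infimum of $P(W)$ over bounded sets $W$ that contain $Z$ in their interior. The Minkowski inequality \cite[Theorem 1.1]{BFM} states the following. If $n\ge3$ and \eqref{eq:EVG} holds, then for every bounded open set $U$ with smooth boundary
\begin{equation}\label{eq:mink}
\theta^{\frac1{n-1}}\Big(\frac{P(U^*)}{n\omega_n}\Big)^{\frac{n-2}{n-1}}\le\frac1{(n-1)n\omega_n}\int_{\partial U}|H| .
\end{equation}
Here $U^*$, the strictly outward minimizing hull, is a bounded set containing $U$.

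\begin{lemma}\label{lem:cap}
There are $c_0,C>0$, depending only on $n$ and $\theta$, with the following property. Let $\Gamma\subset M$ be a smooth embedded two-sided hypersurface, not necessarily complete, and let $0\le\psi\in C_c^\infty(\Gamma)$. If
\[
\mathsf M:=\int_\Gamma|\nabla^\Gamma\psi|+|H|\psi\le c_0,
\]
then $\capa\{\psi\ge1\}\le C\,\mathsf M^{n/(n-1)}$.
\end{lemma}

\begin{proof}
Let $n\ge3$ and $c_0=1$. Choose a regular value $s\in(\frac12,1)$ of $\psi$ such that $\Gamma'=\{\psi\ge s\}$ satisfies $\HH^{n-2}(\partial\Gamma')\le2\mathsf M$. For small $r$, the $r$-neighborhood of $\Gamma'$ has $C^{1,1}$ boundary. This boundary consists of two sheets parallel to $\Gamma'$ and a half-tube around $\partial\Gamma'$, on which $H=1/r+O(1)$. As $r\to0$, its total absolute mean curvature tends to
\[
2\int_{\Gamma'}|H|+\pi\HH^{n-2}(\partial\Gamma')\le C\mathsf M .
\]
Approximate the boundary by smooth ones in $C^1\cap W^{2,1}$ and apply \eqref{eq:mink}. We get $\capa\Gamma'\le C\mathsf M^{(n-1)/(n-2)}\le C\mathsf M^{n/(n-1)}$.

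Let $n=2$. We show that $\{\psi\ge1\}$ is empty if $c_0<\min\{\frac12,\pi\theta\}$. Otherwise $\psi>\frac12$ on a whole component $\gamma$ of $\Gamma$, which must then be a closed curve. By \eqref{eq:riccati}, its $R$-neighborhood has area at most $2R\,\HH(\gamma)+\frac12R^2\int_\gamma|H|$. Letting $R\to\infty$ gives $\int_\gamma|H|\ge2\pi\theta$. Hence $\mathsf M\ge\pi\theta$, a contradiction.
\end{proof}

If $Z\subset\Sigma$ lies in the interior of $W$, then $S\le P(E\cup W)\le S-\HH(Z)+P(W)$. So $\HH(Z)\le\capa Z$. Since $H=n-1$ on $\Sigma$, Lemma \ref{lem:cap} proves Proposition \ref{prop:sob} for smooth $\psi$ with compact support in the regular part; the case $\mathsf M>c_0$ is trivial because $S\le C$. For a general $\psi$, use \eqref{eq:cutoff} to approximate $2\psi$ by such functions in $W^{1,1}$ and almost everywhere, and apply Fatou's lemma. \qed

\subsection{Proof of Proposition \ref{prop:gap}}

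If $n=2$, then $k=0$ and $\theta<1$. Testing stability with locally constant functions shows that $\Sigma$ is connected. Its length tends to $2\pi\theta$, so its first nonzero eigenvalue tends to $\theta^{-2}>1$. From now on let $n\ge3$.

We may assume that the rescaled manifolds converge to a blow-down $C(N)=\R^k\times C'$, where $C'$ contains no line. Let $r$ denote the distance from the base point. The cross-section $N$ is an $\mathrm{RCD}(n-2,n-1)$ space \cite{Ket1}. Let $\varphi_j$ be an orthonormal basis of eigenfunctions of $N$, with eigenvalues $0=\mu_0<\mu_1\le\cdots$. By the Lichnerowicz and Obata theorems \cite{Ket2}, $\mu_1\ge n-1$, and if $\mu_j=n-1$ then $r\varphi_j$ is a multiple of the coordinate of a line factor of $C(N)$. In that case $r\varphi_j$ is a linear combination of $x_1,\dots,x_k$.

Let $H^1(\Sigma)$ be the completion of the smooth functions with compact support in the regular part. By \eqref{eq:cutoff} it contains the Lipschitz functions. For fixed $i$, the classical Michael--Simon inequality applies after an isometric embedding of a neighborhood of $\Sigma$ in Euclidean space. So the Laplacian of $\Sigma$ has discrete spectrum $0=\lambda_0\le\lambda_1\le\cdots$ and bounded orthonormal eigenfunctions $\phi_j$. We take $\phi_0$ constant.

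\medskip
\textbf{Claim.} \emph{Let $\phi$ be normalized eigenfunctions on $\Sigma$ with zero mean, whose eigenvalues $\lambda$ tend to $\lambda_\infty\le n-1$. Then, along a subsequence, $\|\phi-\ell\|_{L^2(\Sigma)}\to0$ for a fixed linear combination $\ell$ of $x_1,\dots,x_k$.}
\medskip

The Claim implies the proposition. Indeed, we may assume that $\lambda_1,\dots,\lambda_{k+1}$ converge in $[0,\infty]$. Suppose exactly $k'$ of the limits are at most $n-1$. The Claim and orthonormality force $k'\le k$. Choose $n-1<\lambda_*<\lambda'<\lim\lambda_{k'+1}$. Then
\[
\lambda'\int f^2\le\int|\nabla^\Sigma f|^2+\lambda'\sum_{j=0}^{k'}\Big(\int f\phi_j\Big)^2 .
\]
By the Claim, the last sum is at most $C\sum_{j=0}^k(\int x_jf)^2+o(1)\int f^2$. It remains to prove the Claim.

\medskip
\textbf{Step 1.} Testing the equation for $\phi$ with $\phi|\nabla\zeta_l|^2$ gives
\begin{equation}\label{eq:cacc}
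\int_\Sigma|\nabla\zeta_l|^2|\nabla^\Sigma\phi|^2\le C\|\phi\|_\infty^2\int_\Sigma\big(|\nabla^2\zeta_l|^2+\lambda|\nabla\zeta_l|^2\big)\to0\qquad\text{as }l\to\infty.
\end{equation}
Also $|\Delta_\Sigma\zeta_l|\le C(|\nabla^2\zeta_l|+|\nabla\zeta_l|)$. So for a suitable $l=l(i)$, the function $f=\zeta_l\phi$ satisfies
\[
\|f-\phi\|_{L^2}+\|\Delta_\Sigma f+\lambda f\|_{L^2}=o(1).
\]
It is smooth, with compact support in the regular part of $\Sigma$.

Let $u\in L^{2n/(n-2)}(M)$ minimize the Dirichlet energy among functions equal to $f$ on $\Sigma$. It exists by the Sobolev inequality that follows from \eqref{eq:isop}. It is bounded and harmonic off $\Sigma$. Its restrictions $u^-$ to $E$ and $u^+$ to $M\setminus\overline E$ are smooth up to the regular part of $\Sigma$. Off $\Sigma$, put $b=\frac12\Delta|\nabla u|^2\ge|\nabla^2u|^2$. Define
\[
\mathsf D=\int_M|\nabla u|^2=\int_\Sigma f\,(u_\nu^--u_\nu^+),\qquad \mathsf B=\int_{M\setminus\Sigma}b,\qquad \mathsf T^\pm=\int_\Sigma|\nabla u^\pm|^2 .
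\]

\medskip
\textbf{Step 2.} We show that these quantities are bounded, and that
\begin{equation}\label{eq:reilly}
\mathsf B=2\lambda\mathsf D+(n-1)(\mathsf T^+-\mathsf T^-)+o(1).
\end{equation}
Since $u$ vanishes on $\Sigma$ near the singular set, the argument for \eqref{eq:cacc} gives $\int_M|\nabla\zeta_l|^2|\nabla u|^2\to0$. Multiplying $\zeta_l$ by a cutoff at infinity, we obtain compactly supported functions $\zeta\to1$, equal to $1$ near the support of $f$, with $\int|\nabla\zeta|^2|\nabla u|^2\to0$.

On the regular part of $\Sigma$, harmonicity gives
\[
\tfrac12\partial_\nu|\nabla u^\pm|^2=-u^\pm_\nu\Delta_\Sigma f-(n-1)(u_\nu^\pm)^2+\nabla^\Sigma f\cdot\nabla^\Sigma u_\nu^\pm-\sff(\nabla^\Sigma f,\nabla^\Sigma f).
\]
Integrate $\zeta^2b$ by parts on both sides of $\Sigma$. The terms with $\sff$ cancel, and we are left with
\begin{multline*}
\int_{M\setminus\Sigma}\big(\zeta^2b+2\zeta\,\nabla^2u(\nabla u,\nabla\zeta)\big)\\
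=-2\int_\Sigma(u_\nu^--u_\nu^+)\Delta_\Sigma f+(n-1)\int_\Sigma\zeta^2\big(|\nabla u^+|^2-|\nabla u^-|^2\big).
\end{multline*}
By \eqref{eq:trace1}, for every $\delta>0$,
\[
\int_\Sigma\zeta^2|\nabla u^\pm|^2\le\delta\int_{M\setminus\Sigma}\zeta^2b+C_\delta\mathsf D+\int_M|\nabla\zeta|^2|\nabla u|^2 .
\]
Taking $\delta$ small and absorbing, we see that $\mathsf B$ and $\mathsf T^\pm$ are finite. Letting $\zeta\to1$ then gives \eqref{eq:reilly} with the error term $o(1)(\mathsf T^++\mathsf T^-)^{1/2}$. It also gives $\mathsf B+\mathsf T^++\mathsf T^-\le C(\mathsf D+1)$. Since $\mathsf D\le C(\mathsf T^++\mathsf T^-)^{1/2}$, all four quantities are bounded.

\medskip
\textbf{Step 3.} We pass to the blow-down, using the stability theory for Sobolev and harmonic functions \cite{AH1,AH2}. By Lemma \ref{lem:center}, $d(\cdot,\Sigma)$ converges to $|r-1|$. A subsequence of $u$ converges in $L^2_{\rm loc}$ to a function $u_\infty\in L^{2n/(n-2)}(C(N))$ of finite energy. On $\{r\ne1\}$ the limit is harmonic and the convergence is locally strong in $W^{1,2}$. Separation of variables gives
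\[
u_\infty=\sum_jc_jr^{\alpha_j}\varphi_j\quad(r<1),\qquad u_\infty=\sum_jc_jr^{-\beta_j}\varphi_j\quad(r>1),
\]
where $\alpha_j\ge0$, $\beta_j=\alpha_j+n-2$ and $\alpha_j\beta_j=\mu_j$. The coefficients on the two sides agree because $u_\infty\in W^{1,2}_{\rm loc}$.

Apply \eqref{eq:trace2} to $u^2$ and to the positive and negative parts of $u$. The right sides tend to $0$ with $t$, uniformly in $i$. Hence $\sum c_j^2=1$ and $c_0=0$.

Next apply \eqref{eq:trace2} to $|\nabla u|^2$. By Step 2 we first get $\int_{U^t}|\nabla u|^2\le Ct$. The Cauchy--Schwarz inequality then bounds the right side of \eqref{eq:trace2} by $C\sqrt t$. So no energy concentrates on $\{r=1\}$, and $\mathsf T^\pm$ converge to the corresponding traces for $u_\infty$. No energy escapes to infinity either, since Caccioppoli's inequality gives
\[
\limsup_i\int_{\{r>2R\}}|\nabla u|^2\le\frac C{R^2}\int_{\{R<r<2R\}}u_\infty^2\to0\qquad\text{as }R\to\infty .
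\]
With $a_j=c_j^2(\alpha_j+\beta_j)$, the function $e(r)=\int_N|\nabla u_\infty|^2(r,\cdot)$ equals $\sum a_j\alpha_jr^{2\alpha_j-2}$ for $r<1$ and $\sum a_j\beta_jr^{-2\beta_j-2}$ for $r>1$. We conclude that
\[
\mathsf D\to\sum a_j,\qquad\mathsf T^-\to\sum a_j\alpha_j,\qquad\mathsf T^+\to\sum a_j\beta_j .
\]

Let $0\le\chi\le1$ be smooth with compact support in $(0,1)\cup(1,\infty)$. Near the support of $\chi(r)$, the functions $|\nabla u|^2$ are bounded in $W^{1,2}$, by the Cheng--Yau estimate and Step 2. They converge weakly to $|\nabla u_\infty|^2$, while $\chi(r)$ converges strongly in $W^{1,2}$. Thus
\[
\mathsf B\ge\int\chi(r)\,b=-\frac12\int\nabla(\chi(r))\cdot\nabla|\nabla u|^2\ \longrightarrow\ \frac12\int_0^\infty\chi\,(r^{n-1}e')'\,dr .
\]
Every term in the series for $(r^{n-1}e')'$ is nonnegative, because $\alpha_j\ge1$ for $j\ge1$. Letting $\chi\uparrow1$, we obtain
\[
\liminf\mathsf B\ge\sum a_j\big[\alpha_j(\alpha_j-1)+\beta_j(\beta_j+1)\big]=\sum a_j\big[2\mu_j+(n-1)(n-2)\big].
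\]
Inserting these limits in \eqref{eq:reilly} gives $\sum_{j\ge1}a_j(\mu_j-\lambda_\infty)\le0$. Since $\mu_j\ge n-1\ge\lambda_\infty$, only indices with $\mu_j=n-1$ occur. Therefore $u_\infty$ agrees on $\{r<1\}$ with a linear combination $\ell$ of $x_1,\dots,x_k$. Applying \eqref{eq:trace2} in $E$ to $(u-\ell)^2$ proves the Claim. \qed

\subsection{Proof of Proposition \ref{prop:ring}}

Let $p=1+1/n$. Let $v$ be the $p$-harmonic function in $\Omega$ with $v=0$ on $\partial G^-$ and $v=1$ on $\partial G^+$, and put $w=|\nabla v|$. We have $0\le v\le1$. By the density estimates, $v$ is continuous on $\overline\Omega$. It is locally $C^{1,\alpha}$ up to the regular part of $\partial\Omega$ \cite{Lieberman}. It is smooth where $w>0$, including at regular boundary points. Since $|\Omega|\le Cm$, comparison with $\min\{1,d(\cdot,G^-)/m\}$ gives
\begin{equation}\label{eq:pcap}
\int_\Omega w^p\le Cm^{1-p}.
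\end{equation}

\medskip
\textbf{Step 1.} We claim that
\begin{equation}\label{eq:bochner}
\int_{\{w>0\}}w^{p-1}|\nabla\log w|^2\le Cm^{2-p}.
\end{equation}
On $\{w>0\}$ let $\nu=\nabla v/w$, and let $\nabla^\top$, $\sff$ and $H=\dv\nu$ refer to the level sets of $v$. The equation $\dv(w^{p-1}\nu)=0$ reads
\begin{equation}\label{eq:Hlevel}
H=-(p-1)\,\partial_\nu\log w .
\end{equation}
The field $Y=\nabla_\nu\nu-H\nu=\nabla^\top\log w-H\nu$ satisfies
\[
\dv Y=\Ric(\nu,\nu)+|\sff|^2-H^2,\qquad Y\cdot\nabla\log w=|\nabla^\top\log w|^2+\frac{H^2}{p-1}.
\]
Define
\[
X=w^{p-1}\Big(Y+\big[n-1-\Lambda m(2v-1)\big]\nu\Big).
\]
By \eqref{eq:Hlevel} and $|\sff|^2\ge H^2/(n-1)$,
\begin{align*}
\dv X&=w^{p-1}\big(\Ric(\nu,\nu)+|\sff|^2+(p-1)|\nabla^\top\log w|^2\big)-2\Lambda mw^p\\
&\ge c\,w^{p-1}|\nabla\log w|^2-2\Lambda mw^p .
\end{align*}
At regular points of $\partial G^\pm$ with $w>0$, the vector $\nu$ is the outer normal of $G^\pm$. The bounds on $H_{G^\pm}$ therefore say that the outward normal component of $X$ on $\partial\Omega$ is nonpositive.

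Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,\delta]$, $\chi=1$ on $[2\delta,\infty)$ and $\chi'\le2/\delta$. Let $\zeta$ be the product of the cutoffs \eqref{eq:cutoff} for $G^-$ and $G^+$. Then $\int_\Omega\dv(\zeta^2\chi(w)X)\le0$. Since $Y\cdot\nabla\log w\ge c|\nabla\log w|^2$, we have
\[
\chi'(w)\,\nabla w\cdot X\ge-C\chi'(w)\,w^p\ge-C\delta^{p-1}.
\]
Moreover $|X|\le Cw^{p-1}(|\nabla\log w|+1)$. Young's inequality now gives
\[
\int_\Omega\zeta^2\chi(w)\,w^{p-1}|\nabla\log w|^2\le Cm\int_\Omega w^p+C\delta^{p-1}+C\int_\Omega w^{p-1}\big(|\nabla\zeta|^2+|\nabla\zeta|\big).
\]
The last integral tends to $0$ as $l\to\infty$, by H\"older's inequality, \eqref{eq:pcap} and \eqref{eq:cutoff}, because $2p\le4$. Letting $\delta\to0$ and using \eqref{eq:pcap} proves \eqref{eq:bochner}.

For $t\ge m$ put $\vartheta=(m/t)^{(3-p)/2}=(m/t)^{1-\frac1{2n}}$, and note that $t\vartheta\ge m$. By \eqref{eq:bochner} and the Cauchy--Schwarz inequality,
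\begin{equation}\label{eq:gradw}
\int_{\{0<w<4/t\}}|\nabla w|\le C\big(m^{2-p}\big)^{1/2}\big(t^{p-3}|\Omega|\big)^{1/2}\le C\vartheta .
\end{equation}

\medskip
\textbf{Step 2.} We claim that, for a large constant $C_0$ and $C_0m\le t\le1$,
\begin{equation}\label{eq:bdry}
\HH(\partial\Omega\cap\{w<1/t\})\le C\big(\vartheta^{\frac n{n-1}}+t\vartheta\big).
\end{equation}
Let $\psi=\psi(w)$ be a smooth cutoff, equal to $1$ on $[1,2/t]$ and supported in $(1/2,4/t)$, with $w|\psi'(w)|\le C$. The coarea formula, \eqref{eq:Hlevel} and \eqref{eq:gradw} give
\[
\int_0^1\!\!\int_{\{v=\tau\}}\big(|\nabla^\top\psi|+|H|\psi\big)\,d\tau\le C\vartheta,\qquad\int_0^1\HH(\{v=\tau,\,w\le1\})\,d\tau\le|\Omega| .
\]
Choose $\tau\in(0,1)$ at which both integrands are at most three times their averages. The set $\{v=\tau\}$ is compact in $\Omega$, so $\psi$ has compact support in the smooth hypersurface $\{v=\tau,\,w>0\}$. If $C_0$ is large, Lemma \ref{lem:cap} applies. It gives a bounded set $W$, containing $\{v=\tau,\,1\le w\le2/t\}$ in its interior, with $P(W)\le C\vartheta^{n/(n-1)}$. By \eqref{eq:isop}, $|W|\le CP(W)$. By \eqref{eq:gradw} we can also choose $a\in(1/t,2/t)$ with $\HH(\Omega\cap\{w=a\})\le Ct\vartheta$.

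Consider the sets
\[
\widetilde G^-=G^-\cup\{w<a,\,v<\tau\}\cup W,\qquad\widetilde G^+=G^+\setminus\big(\{w<a,\,v>\tau\}\cup W\big).
\]
Up to an $\HH$-null set, the essential boundary of $\widetilde G^\pm$ is contained in
\[
(\partial G^\pm\cap\{w\ge a\})\ \cup\ (\Omega\cap\{w=a\})\ \cup\ \{v=\tau,\,w\le1\}\ \cup\ \partial^*W .
\]
Consequently
\[
P(\widetilde G^\pm)\le S-\HH(\partial G^\pm\cap\{w<a\})+C\big(\vartheta^{\frac n{n-1}}+t\vartheta\big).
\]
On the other hand $|\widetilde G^\pm|\ge|G^-|-|W|$, so \eqref{eq:first} gives $P(\widetilde G^\pm)\ge S-Cm-CP(W)$. This proves \eqref{eq:bdry}.

\medskip
\textbf{Step 3.} By \cite{WZ}, a positive $p$-harmonic function on a ball $B_R(y)$ with $\Ric\ge0$ satisfies $|\nabla\log v|(y)\le C(n,p)/R$. Hence there is $C_1\ge1$ such that $w\le1/(2t)$ wherever $d(\cdot,\partial\Omega)\ge C_1t$.

Consider the normal geodesics that enter $\Omega$ from $\partial\Omega$, stopped when they cease to minimize the distance to $\partial\Omega$. Put $A(s)=\int_{\partial\Omega}\Theta(y,s)\,d\HH(y)$. The volume to be estimated is $\int_t^\infty A(s)\,ds$. Since balls of radius $s$ have volume at least $\theta\omega_ns^n$, we have $A(s)=0$ for $s>Cm^{1/n}$.

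Apply \eqref{eq:ray} with $\psi=\min\{1,(2-2tw)_+\}$ and $s=C_1t$, and integrate over $\partial\Omega$. For $C_0m\le t\le1$, \eqref{eq:gradw} and \eqref{eq:bdry} give
\[
A(C_1t)\le\HH(\partial\Omega\cap\{w<1/t\})+Ct\vartheta+Cm\le C\Big(\frac mt\Big)^{1+\frac1{2n-2}}+Cm\Big(\frac tm\Big)^{\frac1{2n}} .
\]
The last term is at most $Cm^{1-\frac1{2n}}$. Integrating up to $Cm^{1/n}$ proves the proposition for $t\ge C_0C_1m$. For smaller $t$ it follows from $|\Omega|\le Cm$. \qed

\appendix
\section{Almost minimizers of the perimeter}\label{app}

We first recall a truncation argument. Let $G$ have finite volume, and put $u(r)=|G\setminus B_r(y)|$. Suppose that $P(G)\le P(G\cap B_r(y))+\Lambda u(r)$ for $r\ge R$. By \eqref{eq:isop},
\[
c\,u^{(n-1)/n}\le P(G\setminus B_r(y))\le\Lambda u-2u'\qquad\text{for almost every }r\ge R .
\]
If $u(R)$ is small in terms of $\Lambda,n,\theta$, integration shows that, up to a null set,
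\begin{equation}\label{eq:trunc}
G\subset B_{R+Cu(R)^{1/n}}(y).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:select}]
In each case we minimize $\Phi_h(G)=\Phi(G)+\int_Gh$, where $h$ is smooth and equal to a nonnegative constant outside a compact set.

Suppose a minimizing sequence $G_l$, with $|G_l|\le2V$, converges locally to $G$ and loses volume $\ell\le3\sigma$ at infinity. Cutting along large spheres and using \eqref{eq:isop}, we get
\[
\liminf\Phi_h(G_l)\ge\Phi_h(G)+c\,\ell^{(n-1)/n}-C\ell .
\]
If $\sigma_0$ is small, it follows that $\ell=0$ and that $G$ is a minimizer. It is bounded by \eqref{eq:trunc}. It is a $(\Lambda,r_0)$-minimizer of the perimeter, with
\[
H_G=n-1-2K(|G|-V)-h .
\]
By elliptic regularity it is a regular domain. In view of \eqref{eq:Phi}, it remains to choose $h$. We need only consider competitors with $\Phi_h(G)\le\Phi_h(O)$.

(a) Take $h=\sigma\psi$, where $|\psi|\le1$, $\psi=1$ outside a compact set, and $\|\psi-(1-2\cdot\mathbf 1_O)\|_{L^1}\le\sigma$. Then $\Phi_h(G)\le\Phi_h(O)$ implies $\Phi(G)+\sigma|G\triangle O|\le3\sigma^2$. In particular $\ell\le3\sigma$. Minimality and $|h|\le\sigma$ give \eqref{eq:inner}.

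For the other two cases, note that a bounded smooth open set $O'$ satisfies
\begin{equation}\label{eq:calib}
P(G\cup O')\le P(G)+C_{O'}|O'\setminus G|,\qquad P(G\cap O')\le P(G)+C_{O'}|G\setminus O'| .
\end{equation}
This follows from submodularity and the divergence theorem, applied to a compactly supported extension of the unit normal of length at most $1$.

(b) Choose a smooth $O'$ with $Z\subset O'\Subset O$ and $|O\setminus O'|\le\sigma$. Take $h\le0$, supported in $O$, with $h=-L$ on $O'$. Then $\Phi_h(G)\le\Phi_h(O)$ implies $\Phi(G)\le\sigma^2$, and so $||G|-V|\le\sigma$. If $L$ is large, \eqref{eq:calib} shows that replacing $G$ by $G\cup O'$ does not increase $\Phi_h$. We may thus assume $G_l\supset O'$. Then $\ell\le\limsup|G_l\setminus O'|\le3\sigma$.

(c) Choose a smooth $O'$ with $O\Subset O'\Subset U$. Take $h\ge0$, vanishing on $O$, with $h=L$ outside $O'$. Again $\Phi(G)\le\sigma^2$. For large $L$, \eqref{eq:calib} allows us to assume $G_l\subset O'$, and no volume is lost.
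\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:center}]
For isoperimetric sets, compare \cite[Theorem 1.2]{APPS2}. Let $B_R(y)$ be a largest ball contained in $G$. By \eqref{eq:riccati}, $R\le1+o(1)$ and
\[
|G|\le P(G)\int_0^R(1-s)_+^{n-1}ds+o(1).
\]
Since $n|G|/P(G)\to1$, we get $R\to1$. Also $\theta\omega_nR^n\le|B_R(y)|\le|G|$, so $|G\setminus B_R(y)|\to0$. By \eqref{eq:inner} and \eqref{eq:trunc}, $G\subset B_{1+o(1)}(y)$. Write $y=(a,y')\in\R^k\times M'$. The barycenter condition gives $a\to0$.

Suppose that $d=d(o,y)$ stays away from $0$ along a subsequence. Divide distances by $\max\{d,1\}$, and pass to a blow-down $\R^k\times C'$. The points $y$ converge to a point $y_\infty\in\{0\}\times C'$ different from the base point. By Bishop--Gromov and volume convergence, $|B_r(y_\infty)|=\theta\omega_nr^n$ for $r\ge1$. Monotonicity of the area ratio extends this identity to all $r>0$. So the blow-down is also a cone with vertex $y_\infty$ \cite{CC}. A cone with two distinct vertices contains a line through them. This line lies in $\{0\}\times C'$, contradicting \eqref{eq:H}. Hence $d\to0$.
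\end{proof}

\begin{proof}[Construction of the cutoffs in \eqref{eq:cutoff}]
Here constants may depend on $G$. If $\sing G$ is empty, take $\zeta_l=1$. Otherwise, cover it by finitely many balls $B_{r_j}$ centered on it, with $2r_j<1/l$ and $\sum r_j^{n-5}<1/l$. Let $\chi_j$ be standard cutoffs, equal to $1$ on $B_{r_j}$ and supported in $B_{2r_j}$. Put $\zeta_l=\eta(\sum\chi_j^4)$, where $\eta:\R\to[0,1]$ is smooth, $\eta(0)=1$, and $\eta=0$ on $[1,\infty)$. On the set where $\sum\chi_j^4\le1$, H\"older's inequality gives
\[
|\nabla\zeta_l|^4+|\nabla^2\zeta_l|^2\le C\sum_jr_j^{-4}\,\mathbf 1_{B_{2r_j}} .
\]
Elsewhere the left side vanishes. The bound $\HH(\partial G\cap B_r)\le Cr^{n-1}$ now yields \eqref{eq:cutoff}.
\end{proof}

\end{document}
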